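\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\bF}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\bfm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\ff}{\mathfrak f}
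\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Sing}{SS}
\DeclareMathOperator{\ord}{ord}

\title[Low-lying zeros for $\PGL_r$ over $\bF_q(T)$]
{Low-lying zeros with arbitrarily large support for cusp forms on $\PGL_r$ over $\bF_q(T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the standard $L$-functions of the cusp forms on $\PGL_r$ over $\bF_q(T)$,
where $r \geq 3$ is prime to $q$, that are of Steinberg type at $0$ and $\infty$ and have
principal squarefree level $N$. For fixed large $q$ and $\deg N \to \infty$, we prove
(1) the Katz--Sarnak prediction for the one-level density, for test functions with Fourier
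support up to a constant times $\log q$ (Theorem~\ref{thm:density}); and
(2) non-vanishing at the central point for a proportion $1 - O(1/\log q)$ of the family
(Corollary~\ref{cor:nonvanishing}).
Both follow from a power saving over the Riemann hypothesis for traces of Hecke operators
summed over primes. We obtain it by bounding the singular support of a sheaf on a space of
skew polynomials.
\end{abstract}

\maketitle

\section{Introduction}

We prove the Katz--Sarnak prediction for the one-level density, with any prescribed Fourier
support, for a family of cusp forms of arbitrary rank $r \geq 3$ in the level aspect.
The base field is $F = \bF_q(T)$. The prime power $q$ has to be large in terms of the
support, but it stays fixed as the level grows.

The conjecture of Katz and Sarnak \cite{KS} places no restriction on the support, and it is
the size of the support that governs applications to central values. For $\GL_2$ over
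$\mathbb Q$, under the Riemann hypothesis, Iwaniec, Luo and Sarnak \cite{ILS} reach $(-2,2)$,
and Baluyot, Chandee and Li \cite{BCL} reach $(-4,4)$ by averaging over the level. In higher
rank there are results with small support by Goldfeld and Kontorovich \cite{GK}, by Matz and
Templier \cite{MT}, and, for principal congruence subgroups, by Shin and Templier \cite{ST},
who also propose the study of such families over function fields \cite[Section 1.3]{ST}.
Over $\bF_q(T)$ with $q$ fixed and large, arbitrary support was obtained by Sawin
\cite{SawProg} for Dirichlet characters of squarefree modulus, and by Wang \cite{Wang},
building on \cite{BDPW,MPPRW}, for quadratic characters. These are families on $\GL_1$.

We treat the function field version of the Shin--Templier family. Throughout, $r \geq 3$ is
prime to $q$, and $N \in A := \bF_q[T]$ is monic, squarefree, prime to $T$ and of degree
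$n \geq 1$. Let $K(N) \subset \prod_{v \neq 0, \infty} \PGL_r(\mathcal O_v)$ be the principal
congruence subgroup. We denote by $\cA(N)$ the multiset of cuspidal automorphic
representations $\pi$ of $\PGL_r$ over $F$ such that $\pi_\infty$ is the Steinberg
representation and $\pi_0$ is an unramified twist of it, where $\pi$ is counted
$\dim (\pi^{0,\infty})^{K(N)}$ times. We write $\bE$ for the average over $\cA(N)$.
The function $L(s,\pi)$ is a polynomial in $q^{-s}$, whose degree is typically close to $rn$.
Its one-level density is
\[
  D(\pi, \phi) := \sum_{t :\, L(\frac12 + it, \pi) = 0}
  \phi\Big( t \, \frac{rn \log q}{2\pi} \Big),
\]
where zeros are counted with multiplicity. We put $e(x) = e^{2\pi i x}$ and
$\hat\phi(y) = \int \phi(x) e(-xy)\,dx$.

\begin{thm}\label{thm:density}
There is a constant $C_r > 1$, depending only on $r$, with the following property.
Let $\sigma \geq 1$ and $q \geq C_r^{\sigma}$. Let $\phi$ be a continuous function with
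$\phi(x) = O((1+|x|)^{-2})$ such that $\hat\phi$ is supported in $[-\sigma,\sigma]$. Then
\[
  \bE\, D(\pi,\phi) = \int_{\mathbb R} \phi(x)\,dx + O_{q,r,\phi}(n^{-1/2}).
\]
\end{thm}

This is the density predicted for unitary symmetry.

\begin{cor}\label{cor:nonvanishing}
For $q \geq C_r$ we have
\[
  \limsup_{\deg N \to \infty} \bE \ord_{s = 1/2} L(s,\pi) \leq \frac{\log C_r}{\log q}.
\]
In particular, $L(\frac12,\pi) \neq 0$ for a proportion at least
$1 - \log C_r/\log q - o(1)$ of $\cA(N)$.
\end{cor}

For comparison, Wang and Wang \cite{WW} recently obtained non-vanishing for a harmonically
weighted proportion $\frac12 - \eps$ of the $\GL_3$ newforms of prime level over $\mathbb Q$.

By the explicit formula, Theorem~\ref{thm:density} is a statement about the sums
\[
  \psi_m(\pi) := \sum_{P \nmid TN,\ \deg P \mid m} \deg P
  \sum_{i=1}^r \alpha_{P,i}(\pi)^{m/\deg P},
\]
where $P$ runs over monic primes and the $\alpha_{P,i}$ are the Satake parameters.
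The Riemann hypothesis gives $q^{-m/2}\psi_m(\pi) = O_r(n)$. Our main estimate gains a power
of $|N| = q^n$ on average. Here $\varphi$ is Euler's function.

\begin{thm}\label{thm:primes}
There is a constant $C \geq 2$, depending only on $r$, such that for all $q$, $N$ and
$m \geq 1$
\[
  q^{-m/2}\, |\bE\, \psi_m(\pi)| \leq 2r\, q^{m/r - m/2}
  + C^{m+n} q^{(r-1)/2}\, |N|^{-(\varphi(r)-1)/2}.
\]
\end{thm}

The saving needs $\varphi(r) \geq 2$, so the method says nothing about the orthogonal family
$r = 2$. The factor $C^{m+n}$ is what limits the support for a given $q$; the conjecture for
all supports with a single $q$ remains open.

The proof runs as follows. The trace of a Hecke operator on $\cA(N)$ is proportional to the
value at the identity of a trace function on $\PGL_r(A/N)$, and the Riemann hypothesis bounds
the mean square of that function. We show that a mean square bound yields a stronger
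pointwise bound if there is a $\nu$-dimensional space of covectors that meets the singular
support only over a set of dimension much less than $\nu$. We then exhibit such a space of
dimension $\varphi(r) n$, for which this set has dimension less than $n$.

Several ingredients go back to earlier work. The description of the family by skew
polynomials underlies the constructions of Cartwright and Steger \cite{CS} and of Lubotzky,
Samuels and Vishne \cite{LSV}. Our sheaves are of the kind introduced by Laumon \cite{Lau}.
Estimating a point count through moments, and through the dimension of a singular locus,
goes back to Hooley and Katz \cite{Hoo}. The use of the singular support to bound values of
arithmetic functions is due to Sawin \cite{SawSup,SawProg}.

\subsection{Overview of the contents}
Section~\ref{sec:recollections} recalls the automorphic objects and expresses Hecke operators
as convolutions on a finite group. Section~\ref{sec:meansquare}, which can be read on its own,
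passes from mean squares to values at a point. In Section~\ref{sec:sheaf} we construct the
sheaf and the compactification to which this applies. Section~\ref{sec:characteristic}
contains the central calculation, that of the characteristic points.
Section~\ref{sec:largefield} deduces the bound over large extensions of $\bF_q$, and
Section~\ref{sec:counting} brings it down to $\bF_q$ by counting Frobenius eigenvalues.
The three results above are proved in Section~\ref{sec:proof}.

\section{Recollections on the automorphic objects}\label{sec:recollections}

\subsection{$L$-functions}
Let $S$ be the set of places consisting of $0$, $\infty$ and the primes dividing $N$, and let
$\pi \in \cA(N)$. We use the following consequences of the work of Lafforgue \cite{Laf} and
Deligne \cite{Del}. The Euler factor at any place $v$ is
$\prod_{i=1}^r (1 - \alpha_{v,i}\, q^{-s \deg v})^{-1}$ with $|\alpha_{v,i}| \leq 1$, and the
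product over all places is
\begin{equation}\label{eq:rh}
  L(s,\pi) = \prod_{i=1}^{d_\pi} \big(1 - e(\theta_{\pi,i})\, q^{1/2-s}\big),
  \qquad \theta_{\pi,i} \in \mathbb R,
\end{equation}
where $d_\pi + 2r$ is the degree of the conductor. The conductor exponent is $r-1$ at $0$ and
at $\infty$. At $P \mid N$ the representation has depth zero, so its parameter is tame and the
exponent is $r - n_P(\pi)$, where $n_P(\pi)$ is the number of non-zero $\alpha_{P,i}$. Hence
\begin{equation}\label{eq:degree}
  d_\pi = rn - 2 - \sum_{P \mid N} n_P(\pi) \deg P.
\end{equation}

\subsection{Skew polynomials}
Let $R = \bF_{q^r}\{\tau\}$ be the ring of polynomials $\sum c_i \tau^i$ with
$\tau c = c^q \tau$. It is left and right Euclidean, and we identify its centre with $A$ by
$T = \tau^r$. Degrees of elements of $R$ are degrees in $\tau$. The ring $R$ is a maximal order
in the division algebra $\mathcal D = R \otimes_A F$ of degree $r$, which is totally ramified
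at $0$ and $\infty$ and split elsewhere. The reduced norm $\Nrd \gamma$ has degree
$\deg\gamma$ in $T$. We write $M_\gamma := R/R\gamma$, and $R^\circ$ for the set of
$\gamma \in R$ with $\Nrd\gamma$ prime to $TN$.

Let $G$ be the algebraic group $(R/N)^\times/(A/N)^\times$ over $\bF_q$. It has dimension
$(r^2-1)n$, we have $G(\bF_q) \cong \prod_{P \mid N} \PGL_r(A/P)$, and
\begin{equation}\label{eq:order}
  |G(\bF_q)| = q^{\dim G} \prod_{P \mid N} \prod_{i=2}^r (1 - |P|^{-i})
  \geq 2^{-n} q^{\dim G}.
\end{equation}
The group $\Gamma := \bF_{q^r}^\times/\bF_q^\times$ embeds in $G(\bF_q)$ and has order at most
$2q^{r-1}$. The characters of $G(\bF_q)$ that are trivial on $\Gamma$ are the
$\chi \circ \Nrd$ with $\chi$ an even Dirichlet character modulo $N$ and $\chi^r = 1$.
We denote the set of these by $\mathfrak X$; it has at most $r^n$ elements.

\subsection{Hecke operators}
A \emph{Hecke function} is a finitely supported function $h$ on $R^\circ$ such that $h(\gamma)$
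depends only on the isomorphism class of $M_\gamma$. Since all one-sided ideals of $R$ are
principal, Hecke functions are the elements of the spherical Hecke algebra of $\GL_r$ away from
$S$ that are supported on integral matrices. Their product is commutative and is given by
\[
  (h_1 * h_2)(\gamma) = \sum_{\gamma = \gamma_1\gamma_2,\ \gamma_2 \text{ monic}}
  h_1(\gamma_1) h_2(\gamma_2).
\]
Let $\lambda_h$ denote the Satake transform, so that $h$ acts on $\pi$ by $\lambda_h(\pi)$.
Let $\one_m$ be the indicator function of the elements of degree $m$. Tamagawa's identity
\cite[Chapter V, Section 4]{Mac} reads
\begin{equation}\label{eq:tamagawa}
  \sum_{m \geq 0} \lambda_{\one_m} X^m = \prod_{P \nmid TN} \prod_{i=1}^r
  \big(1 - \alpha_{P,i}\, (q^{(r-1)/2}X)^{\deg P}\big)^{-1}.
\end{equation}

\begin{defin}
Put $\mathcal Z = \sum_m \one_m X^m$. We define Hecke functions $\mu_m$ and $\Lambda_m$ by
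\[
  \sum_m \mu_m X^m = \mathcal Z^{-1}, \qquad \sum_m \Lambda_m X^m = X \mathcal Z' * \mathcal Z^{-1}.
\]
For a composition $\bfm = (m_1,\dots,m_l)$ of $m$, we put
$d_\bfm := \one_{m_1} * \dots * \one_{m_l}$.
\end{defin}

Thus $d_\bfm(\gamma)$ counts the flags of submodules of $M_\gamma$ whose graded pieces have
dimensions $m_1, \dots, m_l$ over $\bF_{q^r}$. The function $\Lambda_m$ is a linear combination
of the $d_\bfm$ with integer coefficients that do not depend on $q$, and
\begin{equation}\label{eq:lambda-psi}
  \lambda_{\Lambda_m}(\pi) = q^{(r-1)m/2}\, \psi_m(\pi).
\end{equation}
Removing the Euler factors at $S$ from \eqref{eq:rh} leaves a polynomial of degree $O_r(n)$
whose inverse roots have absolute value at most $q^{1/2}$. Therefore
\begin{equation}\label{eq:eigenvalue-bound}
  \lambda_{d_\bfm}(\pi) = O_{m,n,r}(q^{rm/2}) \qquad \text{for } \pi \in \cA(N).
\end{equation}
By the Plancherel formula, every value of a Hecke function is bounded by the supremum of its
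Satake transform on $|\alpha_{P,i}| = 1$. We apply this to the part supported on a given norm,
and find from \eqref{eq:tamagawa} that
\begin{equation}\label{eq:pointwise}
  d_\bfm(\gamma) = O_{m,r}(q^{(r-1)m/2}), \qquad
  |\Lambda_m(\gamma)| \leq r \deg P \cdot q^{(r-1)m/2}.
\end{equation}
In the second bound $\Nrd\gamma$ is a power of $P$ up to a unit; $\Lambda_m$ vanishes on
all other $\gamma$.

\subsection{The family as functions on a finite group}
For a Hecke function $h$ and $b \in G(\bF_q)$, we put
\begin{equation}\label{eq:def-t}
  t_h(b) := \sum_{\substack{\gamma \in R^\circ/\bF_q^\times \\ \gamma \mapsto b}} h(\gamma),
  \qquad
  t_h^0(b) := t_h(b) - \frac{1}{|G(\bF_q)|} \sum_{\chi \in \mathfrak X} \overline{\chi(b)}
  \sum_{b'} t_h(b')\chi(b').
\end{equation}
Both functions are left and right invariant under $\Gamma$. Evaluating
\eqref{eq:lambda-psi} on a one-dimensional representation gives
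\begin{equation}\label{eq:character-term}
  \sum_{b} t_{\Lambda_m}(b)\chi(b) = |\Gamma|\,(1 + q^m + \dots + q^{(r-1)m})
  \sum_{P \nmid TN,\ \deg P \mid m} \deg P \cdot \chi(P)^{m/\deg P}.
\end{equation}

\begin{prop}\label{prop:trace}
We have $\frac12 |G(\bF_q)|/|\Gamma| \leq |\cA(N)| \leq |G(\bF_q)|/|\Gamma|$, and every Hecke
function $h$ satisfies
\[
  \sum_{\pi \in \cA(N)} \lambda_h(\pi) = \frac{|G(\bF_q)|}{|\Gamma|}\, t_h^0(1),
  \qquad
  \sum_{b \in G(\bF_q)} |t_h^0(b)|^2 \leq |\Gamma| \max_{\pi \in \cA(N)} |\lambda_h(\pi)|^2.
\]
\end{prop}

\begin{proof}
Consider the automorphic forms on $\mathcal D^\times/\mathbb G_m$ that are invariant under
$K(N)$, under the units of the completion of $R$ at $0$, and under the whole group at $\infty$.
Since $R$ has class number one and $R^\times = \bF_{q^r}^\times$, they form the space
$\bC[\Gamma \backslash G(\bF_q)]$, on which $h$ acts by
\[
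  f \mapsto \Big( g \mapsto \frac1{|\Gamma|} \sum_b t_h(b) f(b^{-1}g) \Big).
\]

By the Jacquet--Langlands correspondence of Badulescu and Roche \cite{BR}, the automorphic
representations of $\mathcal D^\times$ have multiplicity one and correspond bijectively to the
discrete automorphic representations of $\GL_r$ whose characters at $0$ and $\infty$ do not
vanish on the elliptic regular set. The correspondence preserves these characters up to sign,
and preserves all other local components. The irreducible unitary representations of
$\GL_r(F_v)$ that correspond in this way to the trivial representation are constituents of the
space of functions on the flag variety, so by \cite{Cas} they are the trivial and the Steinberg
representation. A discrete automorphic representation is one-dimensional if it has a
one-dimensional local component, and cuspidal if it has a Steinberg component. Therefore
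$\bC[\Gamma \backslash G(\bF_q)]$ is the orthogonal sum of the span of $\mathfrak X$ and the
spaces $(\pi^{0,\infty})^{K(N)}$, for $\pi$ running over the distinct members of $\cA(N)$.

The first claim follows, as $|G(\bF_q)|/|\Gamma| \geq 2^{(r^2-r-2)n} \geq 2r^n$ by
\eqref{eq:order}. Left convolution by $t_h^0/|\Gamma|$ on $\bC[G(\bF_q)]$ acts by
$\lambda_h(\pi)$ on $(\pi^{0,\infty})^{K(N)}$, and by zero on the orthogonal complement of these
spaces. The other two claims follow by computing its trace and its Hilbert--Schmidt norm.
\end{proof}

\subsection{Extending the constant field}\label{sec:constants}
Let $j \equiv 1$ modulo $r$, modulo $\varphi(r)$ and modulo the degrees of the primes dividing
$N$, and put $Q = q^j$. Then $R \otimes \bF_Q$ is the ring $R$ formed with $Q$ in place of $q$,
and the primes dividing $N$ stay prime. Since $Q \equiv q \bmod r$, composition with the norm
identifies the set $\mathfrak X$ for $\bF_q$ with the one for $\bF_Q$. Everything above applies
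over $\bF_Q$, and we write $t_{h,j}$ and $t_{h,j}^0$ for the resulting functions on $G(\bF_Q)$
when $h$ is $d_\bfm$ or $\Lambda_m$.

\section{From mean squares to values at a point}\label{sec:meansquare}

Let $k = \overline{\bF}_q$ and fix an isomorphism $\Ql \cong \bC$. All functors are derived.
We write $t_{\cG,j}$ for the trace function of a complex $\cG$ on $\bF_{q^j}$-points.
An estimate holds \emph{along a progression} if there is a $J \geq 1$ such that it holds for
all positive $j \equiv 1 \bmod J$; the implied constant may depend on everything except $j$.

A complex $\cG$ on a smooth variety $Y$ has a singular support $\Sing(\cG)$, a closed conical
subset of $T^*Y$ lying over the support of $\cG$. We use the following properties, due to
Beilinson \cite[Theorem 1.4, Lemma 2.2]{Bei} and Saito \cite[Proposition 8.13]{Sai}, and to
Barrett \cite{Bar} for $\Ql$-coefficients.
\begin{enumerate}
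\item[(S1)] Singular support commutes with smooth pullback and with extension of the base field.
\item[(S2)] If $f$ is proper and $\xi \in \Sing(f_*\cG)_y$, then $f^*\xi \in \Sing(\cG)_x$ for
some $x \in f^{-1}(y)$.
\item[(S3)] $\Sing(\cG)$ is the union of the singular supports of the simple perverse
constituents of $\cG$.
\item[(S4)] If $i$ is the inclusion of a smooth subvariety of codimension $\nu$ whose conormal
bundle contains no non-zero element of $\Sing(\cG)$, then $i^*\cG \cong i^!\cG[2\nu](\nu)$.
\end{enumerate}

This section is devoted to the following theorem.

\begin{thm}\label{thm:meansquare}
Let $f \colon \cX \to B$ be a smooth proper morphism of smooth varieties over $\bF_q$, and let
$\cF$ be a perverse sheaf on $\cX$, mixed of weights $\leq w$. Let $\cM$ be a $\bZ$-linear
combination of pure lisse sheaves on $B$ such that along a progression
\begin{equation}\label{eq:hypothesis}
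  \sum_{y \in B(\bF_{q^j})} |t_{f_*\cF,j}(y) - t_{\cM,j}(y)|^2 = O(q^{jw}).
\end{equation}
Let $b \in B(\bF_q)$, let $\Xi \subset T_b^*B$ be a subspace of dimension $\nu$ defined over
$\bF_q$, and let $Z$ be the closed set of points $x$ of $W := f^{-1}(b)$ at which $f^*\Xi$
contains a non-zero element of $\Sing(\cF)$. Suppose that $\dim Z \leq z$, where $z \geq 0$,
and put $w_0 := w - \nu + z + 1$. Then along a progression
\[
  \sum_{x \in (W \setminus Z)(\bF_{q^j})} t_{\cF,j}(x) = t_{\cM,j}(b) + O(q^{jw_0/2}).
\]
\end{thm}

The set $Z$ is closed because it is the image of a closed subset of $W \times \bP(\Xi)$.
We begin with an elementary lemma. The \emph{length} of a finite sum
$\Sigma(j) = \sum_\alpha n_\alpha \alpha^j$ is $\sum_\alpha |n_\alpha|$.

\begin{lemma}\label{lem:powersum}
Suppose that $\Sigma(j) = O(\rho^j)$ for $j \equiv 1 \bmod J$. Then
$\sum_{|\alpha| = \rho'} n_\alpha \alpha^j = 0$ for all $\rho' > \rho$ and all such $j$.
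In particular, $|\Sigma(1)|$ is at most $\rho$ times the length of $\Sigma$.
\end{lemma}

\begin{proof}
The function
$\sum_{l \geq 0} \Sigma(1 + Jl) X^l = \sum_\alpha n_\alpha \alpha/(1 - \alpha^J X)$ has no pole
in $|X| < \rho^{-J}$. Hence $\sum_{\alpha^J = \beta} n_\alpha \alpha = 0$ whenever
$|\beta| > \rho^J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meansquare}]
Near $b$, choose a smooth subvariety $i \colon Y \to B$ through $b$, cut out by $\nu$ equations,
with conormal space $\Xi$ at $b$. For a complex $\cG$ on $B$, let $\Phi(\cG)$ be the stalk of
$i^!\cG[2\nu](\nu)$ at $b$. For a simple perverse sheaf $\cP$ on $B$, pure of weight $\omega$,
define
\[
  \Psi_j(\cP) := \sum_{a > w_0 - \omega} (-1)^a \tr\big(\Fr^j, H^a\Phi(\cP)\big),
\]
and extend $\Psi_j$ linearly to the Grothendieck group of mixed complexes on $B$. The theorem
follows from three claims:
\begin{enumerate}
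\item $\Psi_j(\cM) = t_{\cM,j}(b) + O(q^{jw_0/2})$;
\item $\Psi_j(f_*\cF) = \sum_{x \in (W \setminus Z)(\bF_{q^j})} t_{\cF,j}(x) + O(q^{jw_0/2})$;
\item $\Psi_j(f_*\cF) = \Psi_j(\cM)$ along a progression.
\end{enumerate}

If $\cP$ is a shifted lisse sheaf, then $\Phi(\cP)$ is its stalk at $b$, and $H^a\Phi(\cP)$ has
weights $\leq \omega + a$. This proves (1).

For (2), we may replace $\cF$ by a simple constituent $\cG$, keeping $Z$. It is pure of some
weight $\omega \leq w$. Write $i$ also for the inclusion of $f^{-1}(Y)$, and let $\cH$ be the
restriction of $i^!\cG[2\nu](\nu)$ to $W$. By base change, $H^a(W,\cH) = H^a\Phi(f_*\cG)$.
By (S3) and (S4), $\cH$ agrees with $\cG$ on $W \setminus Z$. The functor $i^!$ has perverse
amplitude $[0,\nu]$ by \cite[4.1.10]{BBD}, and restriction to a closed subset is right exact.
So $\cH|_Z$ lies in perverse degrees $\leq -\nu$, and $H^a(Z,\cH) = 0$ for $a > z - \nu$ by
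\cite[4.2.4]{BBD}. It follows that
\begin{equation}\label{eq:high-degrees}
  H_c^a(W \setminus Z, \cG) \cong H^a\Phi(f_*\cG) \qquad \text{for } a > z - \nu + 1 = w_0 - w.
\end{equation}
This range includes all $a > w_0 - \omega$. In the remaining degrees the left side has weights
$\leq w_0$ by \cite{Del}.

The complex $f_*\cG$ is pure of weight $\omega$, so it is a successive extension of complexes
$\cP[-e]$ with $\cP$ simple of weight $\omega + e$. These extensions split over $k$ by
\cite[5.3.8, 5.4.5]{BBD}, so the corresponding long exact sequences for $H^a\Phi$ have zero
connecting maps. Hence the trace of $\Fr^j$ on $H^a\Phi(f_*\cG)$ is the sum of its traces on the
$H^{a-e}\Phi(\cP)$. As $a > w_0 - \omega$ is equivalent to $a - e > w_0 - (\omega + e)$, we get
\[
  \Psi_j(f_*\cG) = \sum_{a > w_0 - \omega} (-1)^a \tr\big(\Fr^j, H^a\Phi(f_*\cG)\big).
\]
Now (2) follows from \eqref{eq:high-degrees} and the Lefschetz trace formula.

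For (3), write $[f_*\cF] - \cM$ as a combination of simple perverse sheaves. One that is not
geometrically simple is a direct image from a constant field extension of some degree $e > 1$
\cite[5.3.9]{BBD}. For $j \equiv 1 \bmod e$, both its trace function and its $\Psi_j$ vanish,
so after shrinking the progression we can discard it. What remains has the form
\[
  \sum_{\cP_0} \sum_\alpha n_{\cP_0,\alpha}\, [\cP_0 \otimes \alpha^{\deg}],
\]
where the $\cP_0$ are geometrically simple, pure of weight $0$ and pairwise not geometrically
isomorphic. The Gram matrix of their trace functions on $B(\bF_{q^j})$ tends to the identity as
$j \to \infty$ \cite[Theorem 1.7.2]{Kat}. So \eqref{eq:hypothesis} gives
$\sum_\alpha n_{\cP_0,\alpha}\, \alpha^j = O(q^{jw/2})$ for each $\cP_0$. The number
$\Psi_j(\cP_0 \otimes \alpha^{\deg})$ is $\alpha^j$ times a factor that depends only on $\cP_0$,
$j$ and $|\alpha|$. By Lemma~\ref{lem:powersum}, the terms with $|\alpha| > q^{w/2}$ therefore
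contribute zero in total. Each other term is a perverse sheaf $\cP$ of weight $\omega \leq w$.
It satisfies $\Psi_j(\cP) = 0$, because $H^a\Phi(\cP) = 0$ for $a > -\nu$, whereas
$w_0 - \omega > -\nu$.
\end{proof}

\section{The flag sheaf and its compactification}\label{sec:sheaf}

From here until the end of Section~\ref{sec:counting}, we assume that $m \geq rn$.

Put $E := \bF_{q^r} \otimes k \cong k^r$ and $\cR := R \otimes k = E\{\tau\}$; here $\tau$
permutes the factors of $E$ cyclically. The ring $\cR$ contains the commutative ring $k[\tau]$,
and $\cR[1/T]$ is an $r \times r$ matrix algebra over $k[T,1/T]$. We now write
$M_\gamma = \cR/\cR\gamma$ for $\gamma \in \cR$, and use the same notation in families.

Let $V_m$ be the affine space over $\bF_q$ of skew polynomials $\gamma = \sum_{i=0}^m c_i\tau^i$.
Let $V_m^\circ$ be the open subset where $c_0$ and $c_m$ are invertible and $\gamma$ is
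invertible modulo $N$. Its $\bF_q$-points are the elements of $R^\circ$ of degree $m$.
For $\gamma \in V_m^\circ$, the module $M_\gamma$ is free over $E$ with basis
$1, \tau, \dots, \tau^{m-1}$.

\begin{defin}
Let $\bfm$ be a composition of $m$, in which we allow zero parts. Let
$\varpi \colon \Fl_\bfm^\circ \to V_m^\circ$ be the proper morphism that classifies flags of
submodules of $M_\gamma$ whose graded pieces are locally free over $E$ of ranks
$m_1, \dots, m_l$. The \emph{flag sheaf} $\cS_\bfm$ on $V_m$ is the extension by zero of
$\varpi_*\Ql$.
\end{defin}

This construction is invariant under scaling of $\gamma$, so it also defines a complex on
$\bP(V_m)$. Over the fields of Section~\ref{sec:constants}, its trace function is $d_\bfm$.

\begin{lemma}\label{lem:perverse}
Put $w := \dim \bP(V_m) = rm + r - 1$. The restriction of $\cS_\bfm[w]$ to $\bP(V_m^\circ)$ is
perverse and pure of weight $w$.
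\end{lemma}

\begin{proof}
We work over $k$. By Morita equivalence, the stack of $\cR[1/T]$-modules $M$ that are locally
free of rank $m$ over $E$ is the adjoint quotient $[\GL_m/\GL_m]$. A monic $\gamma$ of degree
$m$ with $c_0$ invertible is the same as a pair $(M,v)$ such that
$v, \tau v, \dots, \tau^{m-1}v$ is a basis of $M$. These pairs form an open substack of a vector
bundle over $[\GL_m/\GL_m]$. So $\gamma \mapsto M_\gamma$ is a smooth morphism on $V_m^\circ$,
and $\varpi$ is the pullback along it of the Grothendieck--Springer map for the parabolic
subgroup of type $\bfm$. That map is proper and small, with smooth source.
\end{proof}

The reduction map $\bP(V_m^\circ) \to G$ is not proper. Each $b \in G$ determines an
$n$-dimensional linear subspace $(A/N) \cdot b$ of $R/N$, and we define
\[
  \cX := \{ (b,[\gamma]) \in G \times \bP(V_m) : (\gamma \bmod N) \in (A/N) \cdot b \},
  \qquad f \colon \cX \to G.
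\]
As $m \geq rn$, the map $V_m \to R/N$ is surjective, so $f$ is a projective bundle. The
projection $\cX \to \bP(V_m)$ is an isomorphism over $\bP(V_m^\circ)$, and the complement of this
open subset of $\cX$ is the support of a Cartier divisor. Let $\cF$ be the pullback of
$\cS_\bfm[w]$ to $\cX$. It is the extension by zero of the sheaf of Lemma~\ref{lem:perverse}
along an affine open immersion. Hence $\cF$ is perverse and mixed of weights $\leq w$.
For $j$ as in Section~\ref{sec:constants},
\begin{equation}\label{eq:pushforward-trace}
  t_{f_*\cF,j} = (-1)^w\, t_{d_\bfm,j}.
\end{equation}

\section{Determining the characteristic points}\label{sec:characteristic}

In this section we work over $k$, writing $A/N$ also for $k[T]/N$. The ring $\cR$ lies in the
ring $E((\tau^{-1}))$ of skew Laurent series, in which every monic polynomial is invertible.
For $x = \sum x_i\tau^i$ we put
\[
  x_+ := \sum_{i \geq 0} x_i\tau^i, \qquad \ct(x) := \Tr_{E/k}(x_0).
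\]
Then $\ct(xy) = \ct(yx)$, and $x = 0$ if $\ct(xv) = 0$ for all $v \in \cR[1/T]$.

\begin{defin}
Let $U \subset k[\tau]$ be the span of the $\tau^i$ with $0 < i < rn$ and $i$ prime to $r$.
For $u \in U$ and $x \in \cR$, put $\xi_u(x) := \ct(ux/N)$.
\end{defin}

The functional $\xi_u$ vanishes on $N\cR$ because $\tau$ divides $u$. It vanishes on $k[T]$
because no exponent in $u$ is divisible by $r$. So $\xi_u$ is a covector at $1 \in G$. It is
non-zero for $u \neq 0$, as one sees by taking $x \in E\tau^{rn - \deg u}$. The $\xi_u$ thus
form a subspace $\Xi \subset T_1^*G$ of dimension $\varphi(r)n$, defined over $\bF_q$.
Since $u/N$ contains only negative powers of $\tau$,
\begin{equation}\label{eq:plus}
  \xi_u(x_+) = \ct(ux/N) \qquad \text{for all } x \in E((\tau^{-1})).
\end{equation}

The fibre $W = f^{-1}(1)$ is the projective space of those $\gamma \in V_m$ that are central
modulo $N$. We call $[\gamma] \in W$ \emph{characteristic for} $u \in U \setminus \{0\}$ if
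$f^*\xi_u$ lies in $\Sing(\cF)$ at $(1,[\gamma])$. Let $Z \subset W$ be the closed set of points
that are characteristic for some $u$.

\begin{thm}\label{thm:characteristic}
If $[\gamma]$ is characteristic for $u$, then
\begin{enumerate}
\item $\gamma$ lies in $k[\tau]$; and
\item $\gamma$ divides a power of $u$.
\end{enumerate}
Moreover, $\dim Z \leq n - 1$.
\end{thm}

The proof occupies the rest of the section. By (S1), we may replace $\cX$ by the variety
$\widetilde\cX$ of pairs $(b,\gamma)$ with $\gamma \neq 0$ and $(b,[\gamma]) \in \cX$, and $\cF$
by the pullback of $\cS_\bfm$. Note that $\widetilde\cX$ contains points with $N \mid \gamma$,
and even points with $\Nrd\gamma = 0$. We never describe the sheaf near such points; we only use
its symmetries.

\subsection{Flows}
Let $y$ be a point of a smooth variety $Y$. A \emph{flow at $y$} consists of an \'etale
neighbourhood $(\Omega,o)$ of $(0,y)$ in $\bA^1 \times Y$, with projections $\eps$ and $p$, and a
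morphism $\alpha \colon \Omega \to Y$ that agrees with $p$ on $\eps = 0$. Its \emph{velocity} is
$d\alpha_o(\partial_\eps) \in T_yY$. It \emph{preserves} a complex $\cG$ if
$\alpha^*\cG \cong p^*\cG$. We shrink $\Omega$ freely, and denote by a dot the derivative with
respect to $\eps$ at $o$.

\begin{lemma}\label{lem:flow}
If a flow at $y$ preserves $\cG$, then every $\eta \in \Sing(\cG)_y$ vanishes on its velocity.
\end{lemma}

\begin{proof}
Both $\alpha$ and $p$ are smooth at $o$. By (S1), $\alpha^*\eta$ is the pullback of a covector
along $p$, so it vanishes on $\partial_\eps$.
\end{proof}

\subsection{Characteristic points commute with $u$}
The first flows are algebraic versions of the dressing transformations of integrable systems
\cite{STS}.

\begin{proof}[Proof of Theorem~\ref{thm:characteristic}(1)]
Fix $v \in \cR[1/T]$. Choose $e$ such that $\gamma v$ and $v\gamma$ involve only the $\tau^i$
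with $|i| \leq e$, for all $\gamma \in V_m$. The multiplication map
\[
  \Big(1 + \bigoplus_{-e \leq i < 0} E\tau^i\Big) \times \bigoplus_{0 \leq i \leq e} E\tau^i
  \longrightarrow \bigoplus_{|i| \leq e} E\tau^i
\]
is \'etale at $(1,1)$. So on an \'etale neighbourhood $\Omega$ of the given point in
$\bA^1 \times \widetilde\cX$, there are factorisations of this shape
\[
  1 + \eps\gamma v = g_-g_+, \qquad 1 + \eps v\gamma = h_-h_+,
\]
with all four factors equal to $1$ on $\eps = 0$. They satisfy $g_-g_+\gamma = \gamma h_-h_+$.

In $\Omega \times \operatorname{Spec} k[T]$, let $O_+$ be the open set where $g_+$ and $h_+$ are
invertible, and $O_-$ the open set where $T$, $g_-$ and $h_-$ are invertible. The complement of
$O_-$ is finite over $\Omega$, and $O_+$ contains the locus $\eps = 0$. After shrinking $\Omega$,
the set $O_+$ therefore contains the complement of $O_-$ and the zeros of $N$. Define
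\[
  \gamma' := g_+\gamma h_+^{-1} \text{ on } O_+, \qquad
  \gamma' := g_-^{-1}\gamma h_- \text{ on } O_-, \qquad
  b' := g_+ b\, h_+^{-1}.
\]
The two formulas for $\gamma'$ agree on the overlap, so $\gamma'$ is a skew polynomial.
By the second, $\gamma'$ lies in $V_m$ and has the same coefficient $c_m$ as $\gamma$. By the
first, $\gamma'$ and $\gamma$ differ by invertible factors modulo $TN$. Thus
$(b,\gamma) \mapsto (b',\gamma')$ is a flow on $\widetilde\cX$, and $\gamma' \in V_m^\circ$ if
and only if $\gamma \in V_m^\circ$.

Right multiplication by $h_+^{-1}$ gives an isomorphism $M_\gamma \to M_{\gamma'}$ on $O_+$, and
right multiplication by $h_-$ gives one on $O_-$. They differ by right multiplication by
$h_-h_+ = 1 + \eps v\gamma$, which is the identity on $M_\gamma$. So they glue to an isomorphism
$M_\gamma \cong M_{\gamma'}$ over $\Omega$, and the flow preserves the flag sheaf.

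At $b = 1$ we have $\dot b = (\gamma v - v\gamma)_+$. By Lemma~\ref{lem:flow} and
\eqref{eq:plus},
\[
  0 = \ct\big(u(\gamma v - v\gamma)/N\big) = \ct\big((u\gamma - \gamma u)v/N\big).
\]
As $v$ was arbitrary, $\gamma$ commutes with $u$. The extension $k(\tau)/k(T)$ is Galois with
group the $r$-th roots of unity, and no non-trivial element of this group fixes $u$, because the
exponents in $u$ are prime to $r$. So $u$ generates $k(\tau)$. This subfield has degree $r$ in
the central simple algebra $\cR \otimes_{k[T]} k(T)$ of degree $r$, and is therefore its own
centraliser. Hence $\gamma \in k(\tau) \cap \cR = k[\tau]$.
\end{proof}

\subsection{Characteristic points divide a power of $u$}
The second flows change the module $M_\gamma$ but keep a flag in it. This adapts the argument by
which Mirkovi\'c and Vilonen \cite{MV} show that character sheaves have nilpotent singular
support.

\begin{proof}[Proof of Theorem~\ref{thm:characteristic}(2)]
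By (1) we may take the characteristic point to be $(1,a)$, with $a \in k[\tau]$ monic of some
degree $d \leq m$. We may assume $d \geq 1$.

\emph{Step 1: separating the zeros near infinity.}
The map $(\delta,\beta) \mapsto \delta\beta$, for $\delta$ monic of degree $d$ and
$\beta \in V_{m-d}$, is \'etale at $(a,1)$ by Euclidean division. Near that point, $\Nrd\beta$ is
prime to $TN\Nrd\delta$. Writing $b = b_1\beta$, we obtain an \'etale neighbourhood $\mathcal Y$
of $(1,a)$ in $\widetilde\cX$, which is open in the variety of triples $(b_1,\delta,\beta)$ with
\[
  (\delta \bmod N) \in (A/N) \cdot b_1.
\]
Its base point is $(1,a,1)$. We have $\delta\beta \in V_m^\circ$ if and only if
$\delta \in V_d^\circ$ and $\beta \in V_{m-d}^\circ$. In that case $M_{\delta\beta}$ is an
extension of $M_\beta$ by $M_\delta$. These two modules have disjoint supports, so the extension
splits canonically, as does every flag in it. On $\mathcal Y$, therefore,
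\[
  \cS_\bfm(\delta\beta) \cong \bigoplus_{\bfm' + \bfm'' = \bfm}
  \cS_{\bfm'}(\delta) \otimes \cS_{\bfm''}(\beta),
\]
and $f^*\xi_u$ lies in the singular support of one summand, which we fix.

\emph{Step 2: choosing a flag.}
Identify every $M_\delta$ with the free $E$-module $M$ on $1,\tau,\dots,\tau^{d-1}$, and let
$\theta = \theta_\delta$ be the semilinear operator on $M$ given by left multiplication by $\tau$.
Let $\Fl$ be the variety of flags of type $\bfm'$ of free $E$-submodules of $M$. On
$\mathcal Y \times \Fl$, let $\cG$ be the extension by zero of the restriction of
$\cS_{\bfm''}(\beta)$ to
\begin{equation}\label{eq:locus}
  \{ (b_1,\delta,\beta,\ff) : \delta \in V_d^\circ \text{ and $\ff$ is stable under $\theta$} \}.
\end{equation}
Our summand is the direct image of $\cG$ on $\mathcal Y$. By (S2), there is a
$\theta_a$-stable flag $\ff_0$ such that the pullback of $\xi_u$ lies in $\Sing(\cG)$ at
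$(1,a,1,\ff_0)$.

\emph{Step 3: the flow.}
Let $H_0$ be an $E$-linear endomorphism of $M$ that preserves $\ff_0$. Extend it to a regular
family $H = H(\ff)$, defined near $\ff_0$, such that $H(\ff)$ preserves $\ff$. Put
\[
  \theta' := \theta + \eps\, N(\theta^r)\, \theta H.
\]
Near $\eps = 0$, the vectors $\theta'^{\,l}(1)$ with $0 \leq l < d$ form a basis of $M$. So there
are a unique monic $\delta' = \sum c_i'\tau^i$ of degree $d$ and a unique isomorphism
$(M,\theta') \to M_{\delta'}$ sending $1$ to $1$. Let $\ff'$ be the image of $\ff$.

Since $N(\theta^r)$ is $E$-linear and commutes with $\theta$, expanding a power gives
\[
  \theta'^{\,i} = \theta^i + \eps\, N(\theta^r)\, \Theta_i, \qquad
  \Theta_i|_{\eps = 0} = \sum_{0 \leq l < i} \theta^{i-l} H \theta^l,
\]
where $\Theta_i$ is regular in all the variables. Put $y := \sum_i c_i'\,\Theta_i(1) \in M$,
viewed as a polynomial of degree less than $d$. The relation $\sum_i c_i'\,\theta'^{\,i}(1) = 0$
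says that $\delta' + \eps Ny$ vanishes in $M_\delta$. Hence
\begin{equation}\label{eq:lift}
  \delta' + \eps N y = h\delta
\end{equation}
for a skew polynomial $h$, which is regular in all the variables because $\delta$ is monic, and
equals $1$ on $\eps = 0$. So $\delta' \equiv h\delta \bmod N$, and
\[
  (b_1,\delta,\beta,\ff) \mapsto (hb_1,\delta',\beta,\ff')
\]
is a flow on $\mathcal Y \times \Fl$.

We check that it preserves $\cG$. It fixes $\beta$, so we need to show that the preimage of the
locus \eqref{eq:locus} is that same locus. By \eqref{eq:lift}, $\delta'$ is invertible modulo $N$
if and only if $\delta$ is. The constant term of $\delta$ is invertible if and only if $\theta$
is bijective, and $\theta' = \theta(1 + \eps N(\theta^r)H)$. Finally, consider the map
$(\eps,\ff,\theta) \mapsto (\eps,\ff,\theta')$, with $\theta$ now running over all semilinear
operators. It is \'etale along $\eps = 0$, and it maps the smooth subvariety where $\ff$ is
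$\theta$-stable into itself. Near $\eps = 0$ the preimage of that subvariety is smooth of the
same dimension, and hence equal to it.

\emph{Step 4: the velocity.}
Differentiating \eqref{eq:lift} gives $\dot\delta + Ny = \dot h a$ with $\deg\dot\delta < d$.
So $\dot b = \dot h = (Nya^{-1})_+$. By Lemma~\ref{lem:flow} and \eqref{eq:plus},
\[
  0 = \xi_u(\dot b) = \ct(uya^{-1}).
\]
This expression depends only on $y$ modulo $\cR a$, because $\tau$ divides $u$. Write
$a = \sum c_i\tau^i$ and $a_l := \sum_{i > l} c_i\tau^{i-l}$. At the base point we have
$y \equiv \sum_{l < d} a_l H_0(\tau^l)$, so that
\begin{equation}\label{eq:almost-trace}
  0 = \sum_{0 \leq l < d} \ct\big(a_l \cdot H_0(\tau^l)u \cdot a^{-1}\big).
\end{equation}
The functional $x \mapsto \ct(a_l x a^{-1})$ vanishes on $\cR a$, because $\tau$ divides $a_l$.
As $a^{-1}a_l = \tau^{-l} + O(\tau^{-d})$, it sends $x = \sum_{i<d} x_i\tau^i$ to
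$\Tr_{E/k}(x_l)$. Let $\rho_u$ be the $E$-linear endomorphism of $M_a$ given by right
multiplication by $u$. Then \eqref{eq:almost-trace} says that $\tr_k(\rho_u H_0) = 0$.

This holds for every $H_0$ in the parabolic subalgebra of
$\operatorname{End}_E(M) \cong \mathfrak{gl}_d^{\,r}$ defined by $\ff_0$. The orthogonal
complement of a parabolic subalgebra for the trace form consists of nilpotent elements.
So $\rho_u$ is nilpotent, which means that $a$ divides a power of $u$.
\end{proof}

\subsection{The dimension}

\begin{proof}[End of the proof of Theorem~\ref{thm:characteristic}]
On the projective space $W$, the condition $N \mid \gamma$ is given by $n$ linear equations.
If $\dim Z \geq n$, then some $[\gamma] \in Z$ satisfies it. By (1) and (2), the polynomial
$N(\tau^r) \in k[\tau]$ then divides a power of some non-zero $u \in U$. This polynomial is
squarefree of degree $rn$, since $N$ is squarefree and prime to $T$, and $r$ is prime to $q$.
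That contradicts $\deg u < rn$.
\end{proof}

\section{The bound over large constant fields}\label{sec:largefield}

From now on we put
\[
  w_0 := rm + r - 1 - (\varphi(r) - 1)n.
\]

\begin{prop}\label{prop:largefield}
Along a progression, $t^0_{\Lambda_m,j}(1) = O(q^{jw_0/2})$.
\end{prop}

\begin{proof}
It suffices to prove this for each $d_\bfm$ in place of $\Lambda_m$. Let $j$ and $Q = q^j$ be as
in Section~\ref{sec:constants}. We first realise the term subtracted in \eqref{eq:def-t} by lisse
sheaves. Each $\chi \in \mathfrak X$ is the trace function of a rank one lisse sheaf of finite
order on $G$. By the Lefschetz trace formula, $\sum_b t_{d_\bfm,j}(b)\chi(b)$ is an integral
combination of $j$-th powers of Weil numbers. By \eqref{eq:order}, $1/|G(\bF_Q)|$ is a power
series in $1/Q$ with integer coefficients. Truncating this series, we get a $\bZ$-linear
combination $\cM$ of pure lisse sheaves such that, uniformly on $G(\bF_Q)$,
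\[
  t_{d_\bfm,j} - t^0_{d_\bfm,j} = (-1)^w t_{\cM,j} + O(Q^{-\dim G}).
\]
By Proposition~\ref{prop:trace} and \eqref{eq:eigenvalue-bound} over $\bF_Q$,
\[
  \sum_{b \in G(\bF_Q)} |t^0_{d_\bfm,j}(b)|^2 = O(Q^{r-1} \cdot Q^{rm}) = O(Q^w).
\]
In view of \eqref{eq:pushforward-trace}, this is hypothesis \eqref{eq:hypothesis}. By
Theorem~\ref{thm:characteristic}, we can apply Theorem~\ref{thm:meansquare} at $b = 1$ with
$\nu = \varphi(r)n$ and $z = n-1$, for which $w - \nu + z + 1 = w_0$. We obtain
\[
  t^0_{d_\bfm,j}(1) = \sum_{[\gamma] \in (Z \cap \bP(V_m^\circ))(\bF_Q)} d_\bfm(\gamma)
  + O(Q^{w_0/2}).
\]
By \eqref{eq:pointwise}, the sum over $Z$ is $O(Q^{n-1+(r-1)m/2})$. This is $O(Q^{w_0/2})$,
because $m \geq rn \geq (\varphi(r)+1)n$.
\end{proof}

\section{Counting Frobenius eigenvalues}\label{sec:counting}

The implied constant in Proposition~\ref{prop:largefield} is uncontrolled. We make it
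exponential in $m$ by means of Lemma~\ref{lem:powersum}. The letter $C$ denotes constants that
depend only on $r$.

\begin{prop}\label{prop:uniform}
We have $|t^0_{\Lambda_m}(1)| \leq C^m q^{w_0/2}$.
\end{prop}

For this we describe $\Lambda_m$ by equations of bounded degree in $O_r(m)$ variables. The tool
is a skew version of the expression of the M\"obius function as a Ramanujan sum.

\begin{lemma}\label{lem:ramanujan}
Let $\delta \in R^\circ$ be monic of degree $i \geq 1$. For $e \in \{0,1\}$, let $n_e(\delta)$ be
the number of $x \in R$ of degree less than $i$ such that $Rx + R\delta = R$ and the coefficient
of $\tau^{i-1}$ in $x$ is $e$. Then $\mu_i(\delta) = n_0(\delta) - n_1(\delta)$.
\end{lemma}

\begin{proof}
Put $\mu' = n_0 - n_1$ and $\mu'(1) = 1$. For any $x$ of degree less than $i$, write
$Rx + R\delta = R\delta_2$ with $\delta_2$ monic, and $\delta = \delta_1\delta_2$,
$x = x_1\delta_2$. Then $\deg x_1 < \deg\delta_1$ and $Rx_1 + R\delta_1 = R$, and the coefficient
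of $\tau^{i-1}$ in $x$ is that of $\tau^{\deg\delta_1 - 1}$ in $x_1$. The case $\delta_1 = 1$
corresponds to $x = 0$. There are as many $x$ with this coefficient $0$ as with this coefficient
$1$, so $\sum_{\delta = \delta_1\delta_2} \mu'(\delta_1) = 0$. This is the recursion that defines
$\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
For $j$ and $Q = q^j$ as in Section~\ref{sec:constants}, put
\[
  \Sigma(j) := (Q-1)\, |G(\bF_Q)|\, t^0_{\Lambda_m,j}(1).
\]
We claim that for these $j$ it is given by a sum $\sum n_\alpha\alpha^j$ of length at most $C^m$.
Granting this, Lemma~\ref{lem:powersum} and Proposition~\ref{prop:largefield} give
$|\Sigma(1)| \leq C^m q^{1 + \dim G + w_0/2}$, and the proposition follows from \eqref{eq:order}.

Length is subadditive and submultiplicative, and $|G(\bF_Q)|$ has length at most $2^{rn}$.
The sum over $P$ in \eqref{eq:character-term} is the alternating trace of $\Fr^{jm}$ on the
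compactly supported cohomology of a tame rank one sheaf on $\bP^1 \setminus S$, so it has length
at most $n+2$. Hence the characters in \eqref{eq:def-t} contribute length at most
$2r^{n+2}(n+2)$ to $\Sigma$.

It remains to consider
\[
  (Q-1)\, t_{\Lambda_m,j}(1) = \sum_{i=0}^{m-1} (m-i) \sum_\gamma (\one_{m-i} * \mu_i)(\gamma),
\]
where $\gamma$ runs over the points of $V_m^\circ(\bF_Q)$ that are central modulo $N$.
Let $i \geq 1$. If $x$ and $\delta$ are as in Lemma~\ref{lem:ramanujan}, then $y \mapsto yx$ maps
$R$ onto $M_\delta$, and its kernel is generated by an element of degree $i$. So there is a unique
pair $y, y'$ of degrees less than $i$ with $yx + y'\delta = 1$. By the lemma, the inner sum is
therefore the difference, between $e = 0$ and $e = 1$, of the numbers of $\bF_Q$-points of the
system
\[
  \gamma = \gamma_1\delta, \quad yx + y'\delta = 1, \quad x_{i-1} = e, \quad
  c_0c_0' = c_mc_m' = 1, \quad \gamma \equiv \lambda, \quad \lambda\lambda' \equiv 1 \pmod N.
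\]
Here $\gamma = \sum c_l\tau^l \in V_m$, $\gamma_1 \in V_{m-i}$, $\delta$ is monic of degree $i$,
$x,y,y' \in V_{i-1}$, $c_0',c_m' \in V_0$ and $\lambda,\lambda' \in A/N$. For $i = 0$ the inner
sum is a single such count, without $x$, $y$ and $y'$. In coordinates over $\bF_q$, each system
consists of $O_r(m)$ equations $F_l = 0$ of degree at most $2$ in $O_r(m)$ variables.

Up to a power of $Q$, its number of solutions is the additive character sum of the cubic
polynomial $\sum_l z_lF_l$, in $O_r(m)$ variables. By a theorem of Bombieri \cite{Bom}, the
$L$-function of the character sum of a polynomial of degree $d$ in $a$ variables has total degree
at most $(4d+5)^a$. So each count has length at most $C^m$, which proves the claim.
\end{proof}

\section{Proof of the density theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
By \eqref{eq:lambda-psi} and Proposition~\ref{prop:trace},
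\[
  q^{-m/2}\,|\bE\,\psi_m(\pi)| \leq 2q^{-rm/2}\, |t^0_{\Lambda_m}(1)|.
\]
For $m \geq rn$, the theorem now follows from Proposition~\ref{prop:uniform}.

Let $m < rn$. An element of degree $m$ that is central modulo $N$ lies in $A$, where it has
degree $m/r$ in $T$. So by \eqref{eq:pointwise},
\[
  |t_{\Lambda_m}(1)| \leq r\, q^{(r-1)m/2} q^{m/r},
\]
which accounts for the first term of the theorem. By \eqref{eq:character-term} and
\eqref{eq:order},
\[
  q^{-rm/2}\, |t_{\Lambda_m}(1) - t^0_{\Lambda_m}(1)|
  \leq C^n q^{r - 1 + rm/2 - (r^2-1)n} \leq C^n q^{(r-1)/2}\, |N|^{-(r^2/2 - 1)},
\]
which is covered by the second.
\end{proof}

In what follows, implied constants may depend on $q$, $r$ and $\phi$. Splitting the sum according
to whether $q^{\deg v} \leq n$, we find
\begin{equation}\label{eq:bad-places}
  \sum_{v \in S} \deg v \cdot q^{-(\deg v)/2} = O(\sqrt n).
\end{equation}

\begin{lemma}\label{lem:conductor}
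We have $\bE\, d_\pi = rn + O(\sqrt n)$.
\end{lemma}

\begin{proof}
Let $P \mid N$ and suppose that $n_P(\pi) > 0$. Then the supercuspidal support of $\pi_P$ contains
an unramified character of $\GL_1$. Taking invariants under the first congruence subgroup is exact
and commutes with parabolic induction. So every irreducible constituent of these invariants occurs
in a representation of $\GL_r(A/P)$ that is parabolically induced from $1 \boxtimes \rho$, with
$\rho$ an irreducible representation of $\PGL_{r-1}(A/P)$. The squares of the dimensions of all
such constituents add up to at most
\[
  |\bP^{r-1}(A/P)|^2 \cdot |\PGL_{r-1}(A/P)| = O\big(|\PGL_r(A/P)|/|P|\big).
\]
By the proof of Proposition~\ref{prop:trace}, the direct sum of the spaces
$(\pi^{0,\infty})^{K(N)}$ embeds in the regular representation of $G(\bF_q)$, and its dimension is
at least $|G(\bF_q)|/2|\Gamma|$. Hence $n_P(\pi) > 0$ holds for a proportion $O(1/|P|)$ of
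$\cA(N)$. Now apply \eqref{eq:degree} and \eqref{eq:bad-places}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
By \eqref{eq:rh} and Poisson summation,
\[
  D(\pi,\phi) = \sum_{i=1}^{d_\pi} \sum_{l \in \bZ} \phi\big(rn(\theta_{\pi,i} + l)\big)
  = \frac1{rn} \sum_{|m| \leq \sigma rn} \hat\phi\Big(\frac m{rn}\Big)
  \sum_{i=1}^{d_\pi} e(m\theta_{\pi,i}).
\]
By Lemma~\ref{lem:conductor}, the term $m = 0$ has average $\hat\phi(0) + O(n^{-1/2})$.
For $m \geq 1$, comparing the logarithm of \eqref{eq:rh} with that of the Euler product gives
\[
  \Big| \sum_i e(m\theta_{\pi,i}) + q^{-m/2}\psi_m(\pi) \Big|
  \leq r\, q^{-m/2} \sum_{v \in S,\ \deg v \mid m} \deg v.
\]
The sum of the right side over all $m \geq 1$ is $O(\sqrt n)$ by \eqref{eq:bad-places}.

Let $C$ be the constant of Theorem~\ref{thm:primes}, and take $C_r := C^{8r}$. For
$m \leq \sigma rn$ and $q \geq C_r^\sigma$ we have $C^{m+n} \leq C^{2\sigma rn} \leq q^{n/4}$.
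Since $r \geq 3$ and $\varphi(r) \geq 2$, that theorem gives
\[
  \sum_{1 \leq m \leq \sigma rn} q^{-m/2}\,|\bE\,\psi_m(\pi)|
  \leq 2r \sum_{m \geq 1} q^{-m/6} + \sigma rn\, q^{(r-1)/2} q^{-n/4} = O(1).
\]
The sums with $m < 0$ are the complex conjugates of those with $m > 0$. So the terms
$m \neq 0$ contribute $O(n^{-1/2})$ to $\bE\, D(\pi,\phi)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonvanishing}]
Take $\sigma = \log q/\log C_r$ and
$\phi(x) = \big(\sin(\pi\sigma x)/(\pi\sigma x)\big)^2$. Then $\hat\phi$ is supported in
$[-\sigma,\sigma]$ and $\int\phi = 1/\sigma$. Since $\phi \geq 0$ and $\phi(0) = 1$, we have
$\ord_{s=1/2} L(s,\pi) \leq D(\pi,\phi)$, and Theorem~\ref{thm:density} gives the bound.
\end{proof}

\end{document}
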